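\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\M{\mathbf{M}}
\def\B{\mathbf{B}}
\def\S{\mathbf{S}}
\def\Dcal{\mathcal{D}}
\def\Pcal{\mathcal{P}}
\def\Qcal{\mathcal{Q}}
\def\Bcal{\mathcal{B}}
\def\Ecal{\mathcal{E}}
\def\Scal{\mathcal{S}}
\def\Ucal{\mathcal{U}}
\def\II{{\rm II}}
\def\sn{\operatorname{sn}}
\def\dist{\operatorname{dist}}
\def\ltr{\operatorname{\underline{tr}}}
\def\<{\langle}
\def\>{\rangle}

\title{Rigidity of spherical caps without boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
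Using a Dirac operator twisted by the Poincar\'e metric, we show that in every dimension a spherical cap of radius at least $\pi/2$ is rigid among metrics that decrease neither lengths nor scalar curvature. No condition is imposed on the boundary, and the range of radii is optimal. For the other geodesic balls in space forms, each half of the ball is rigid by itself. We also show that for $n\ge3$ Llarull's theorem remains true on $\S^n$ minus any finite subset of a closed hemisphere, but that it fails for general finite sets.
\end{abstract}

\maketitle

\section{Introduction}

One way to study a lower bound on scalar curvature is to ask whether a model space can be enlarged without losing scalar curvature. Llarull \cite{Lla98} proved that the round sphere cannot. For models with boundary one usually controls the mean curvature as well, as in the following result \cite[Theorem 1.5]{HLS}.\footnote{Throughout, $(\M,\hat g)$ is the simply connected space form of dimension $n\ge2$ and sectional curvature $\kappa$, and $\hat R=n(n-1)\kappa$. Mean curvatures are taken with respect to the outward normal, so that the Euclidean unit ball has $H=n-1$. We write $\hat H$ for $H_{\hat g}$.}

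\begin{theorem}[Hu--Liu--Shi]\label{HLSthm}
Let $\B$ be a closed geodesic ball in a $3$-dimensional space form. If a metric $g$ satisfies $g\ge\hat g$ and $R_g\ge\hat R$ on $\B$, and $H_g\ge\hat H$ on $\partial\B$, then $g=\hat g$.
\end{theorem}

Results of this kind are now available in all dimensions, for maps from spin manifolds, and for wider classes of models \cite{Lot21,CZ24,BBHW24,WX23,WX25}. Recently the spin assumption was removed for the sphere and for Euclidean and hyperbolic balls \cite{WWXZ26,JW26}. For models with boundary, all these theorems assume the mean curvature inequality on the whole boundary. Gromov asked when one can do without it (\cite{Gro18}, \cite[\S\S3.8--3.9]{Gro19}; cf.\ \cite{Xie21,WX24}).

\begin{question}[Gromov]\label{GQ}
Let $\Sigma$ be a closed subset of the unit sphere $\S^n$, and let $g\ge\hat g$ be a possibly incomplete metric on $\S^n\setminus\Sigma$ with $R_g\ge n(n-1)$. For which $\Sigma$ must $g$ equal $\hat g$? For which $\Sigma$ is at least $R_g>n(n-1)$ impossible?
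\end{question}

Two cases have received particular attention. In the first, $\S^n\setminus\Sigma$ is a hemisphere or a larger cap. Here Xie \cite{Xie21} obtained estimates that become sharp as $n\to\infty$. In the second, $\Sigma$ is finite, and Gromov conjectured that rigidity always holds (see \cite[\S1]{BBHW24}). For $n\ge3$ this is known for two antipodal points \cite{Gro19,HLS,HKKZ,BBHW24,WX23}, and for any finite set if $g$ is assumed to be an $L^\infty$ metric \cite{CLZ24,WX24}.

Our main result settles the first case. Let $\B_T\subset\S^n$ be a closed ball of radius $T\in(0,\pi)$.

\begin{theorem}\label{capThm}
Let $T\ge\pi/2$. If a metric $g$ on $\B_T$ satisfies
\[
g\ge\hat g\quad\text{and}\quad R_g\ge n(n-1),
\]
then $g=\hat g$. On the other hand, for each $T<\pi/2$ there is a metric $g>\hat g$ on $\B_T$ with $R_g>n(n-1)$.
\end{theorem}

Thus the mean curvature hypothesis of Theorem~\ref{HLSthm} is superfluous when $\hat H\le0$. When $\hat H>0$, half of the ball is already rigid.

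\begin{theorem}\label{halfThm}
Let $\B\subset\M$ be a closed geodesic ball with $\hat H>0$. Let $\Pi$ be a totally geodesic hypersurface through its center, and let $\B^+$ be one of the two closed halves of $\B$. If a metric $g$ on $\B^+$ satisfies
\[
g\ge\hat g,\quad R_g\ge\hat R\ \text{ on }\B^+,\qquad H_g\ge\hat H\ \text{ on }\B^+\cap\partial\B,
\]
then $g=\hat g$. On the other hand, for each compact $K\subset\B^+\setminus\Pi$ there is a metric on $\B$ for which all three inequalities are strict on $K$.
\end{theorem}

Nothing is assumed about the mean curvature of the flat face or about the angle along its edge. Together, Theorems~\ref{capThm} and~\ref{halfThm} contain Theorem~\ref{HLSthm} and its analogue in every dimension.

Both follow from a classification that allows arbitrary behavior of $g$ near $\Pi$. Let $\sn$ be the solution of $\sn''+\kappa\sn=0$ with $\sn(0)=0$ and $\sn'(0)=1$. Given a totally geodesic \emph{axis} $A\subset\Pi$ of dimension $n-2$, let $\theta\in(0,\pi)$ be the angle around $A$ on one side of $\Pi$, and put $\rho=\sn(\dist(\cdot,A))$.

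\begin{theorem}\label{openThm}
Let $N$ be either an open hemisphere with equator $\Pi$, or the set $\B^+\setminus\Pi$ of Theorem~\ref{halfThm}. A metric $g$ on $N$ satisfies $g\ge\hat g$, $R_g\ge\hat R$ and, in the second case, $H_g\ge\hat H$ on $N\cap\partial\B$, if and only if
\begin{equation}\label{lune}
g=\hat g+\alpha(\theta)\rho^2\,d\theta^2
\end{equation}
for an axis $A\subset\Pi$ (through the center of $\B$, in the second case) and a smooth function $\alpha\ge0$. In particular, $g$ has constant curvature $\kappa$.
\end{theorem}

A version for maps of nonzero degree from spin manifolds is given in Theorem~\ref{mapThm}. For the second case of Question~\ref{GQ} we prove the following.

\begin{theorem}\label{punctThm}
Let $n\ge3$, and let $\Sigma\subset\S^n$ be finite.
\begin{enumerate}[\rm(1)]
\item If $\Sigma$ lies in a closed hemisphere, then $\hat g$ is the only metric $g$ on $\S^n\setminus\Sigma$ with $g\ge\hat g$ and $R_g\ge n(n-1)$. This applies to every set of at most $n+1$ points.
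\item For each $L>0$ there is $\delta=\delta(n,L)>0$ such that, if $\Sigma$ is $\delta$-dense, then $\S^n\setminus\Sigma$ carries a metric $g>\hat g$ with $R_g>L$.
\end{enumerate}
\end{theorem}

Part (2) disproves the conjecture on finitely many punctures, and it shows that the $L^\infty$ assumption in \cite{CLZ24} cannot be dropped. We do not determine the least number of punctures for which rigidity fails, and we do not treat maps from non-spin manifolds.

Let us describe the method. We use the operator of Wang and Xie \cite{WX25}, which builds on \cite{Lla98,GS02,Lot21,CZ24}. It is a Dirac operator twisted by the spinors of a conformal metric $u^{-2}\hat g$, with a potential given by $d\log u$. In \cite{WX25} the conformal metric has nonnegative curvature operator, and the curvature and potential terms are estimated separately. For a hemisphere we take $u$ to be the height function. Then $u^{-2}\hat g$ is hyperbolic, and the curvature term has the wrong sign. The new observation is that the two terms add up to
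\[
u^{-2}\sum_{i\ne j}(1-x_i)(1-x_j),
\]
where the $x_i$ are commuting symmetric operators of norm at most $1$. This sum is nonnegative (Section~\ref{secDirac}).

The potential blows up where $u=0$, and this replaces the boundary condition. As with the barriers for Gromov's $\mu$-bubbles, it has to be perturbed slightly. We then pass to a limit, in the manner of \cite{BBHW24,WX23}, and obtain a parallel section (Section~\ref{secExist}). This section forces $g-\hat g$ to come from a Codazzi tensor of rank at most one, which leads to \eqref{lune} (Section~\ref{secRig}). Other choices of $u$ give a unique continuation principle for $g-\hat g$, on which Theorem~\ref{punctThm}(1) rests (Section~\ref{secGen}).

\section{Elements of the Dirac operator technique}\label{secDirac}

In this section $N\subset\M$ is a domain, $g\ge\hat g$ is a metric on $N$, and $u$ is a smooth positive function on $N$. For tangent vectors, $\<\cdot,\cdot\>$, $|\cdot|$ and $\hat\nabla$ refer to $\hat g$, and we use $\hat g$ to identify bilinear forms with endomorphisms. Integrals are taken with respect to $g$.

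\subsection{A bundle adapted to two metrics}

Put
\begin{equation}\label{ZWm}
Z=\hat\nabla\log u,\qquad W=u^{-1}\hat\nabla^2u+\kappa I,\qquad m=\kappa+|Z|^2,\qquad S=W-\tfrac m2I.
\end{equation}
The connection
\begin{equation}\label{nablau}
\nabla^u_XY=\hat\nabla_XY-\<Z,Y\>X+\<X,Y\>Z
\end{equation}
preserves $\hat g$. It corresponds to the Levi-Civita connection of $u^{-2}\hat g$ under $Y\mapsto uY$. Differentiating $Z$ and using the formula for curvature under a conformal change, we find
\begin{equation}\label{curvu}
\begin{gathered}
\nabla^u_XZ=(W-mI)X,\\
R^u(X,Y)V=\<Y,V\>SX-\<SX,V\>Y+\<SY,V\>X-\<X,V\>SY.
\end{gathered}
\end{equation}

Let $a\ge I$ be the symmetric endomorphism with $g(X,Y)=\<aX,aY\>$. Let $E=\bigwedge^*TN$, with the inner product $(\cdot,\cdot)$ induced by $\hat g$, and define
\[
c(X)=aX\wedge{}-\iota_{aX},\qquad \hat c(X)=X\wedge{}+\iota_X .
\]
Then $c(X)$ is skew with square $-g(X,X)$, while $\hat c(Y)$ is symmetric with square $|Y|^2$, and the two anticommute.

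The connection $\nabla^a=a\nabla^ga^{-1}$ preserves $\hat g$ and extends to $E$. Put $\Xi=\nabla^u-\nabla^a$ and, with $\hat e_i$ a $\hat g$-orthonormal frame, define a metric connection on $E$ by
\begin{equation}\label{connE}
\nabla_X=\nabla^a_X-\frac14\sum_{i,j}\<\Xi_X\hat e_i,\hat e_j\>\,\hat c(\hat e_i)\hat c(\hat e_j).
\end{equation}
It satisfies $[\nabla_X,c(Y)]=c(\nabla^g_XY)$ and $[\nabla_X,\hat c(Y)]=\hat c(\nabla^u_XY)$. Locally, $E$ is therefore a spinor bundle of $g$ twisted by a bundle whose curvature, by \eqref{curvu}, is
\begin{equation}\label{twist}
\tfrac14[\hat c(SX),\hat c(Y)]+\tfrac14[\hat c(X),\hat c(SY)].
\end{equation}

From now on $e_i$ is a $g$-orthonormal frame and $c_i=c(e_i)$. Let $L$ be a linear map from a subspace of $T_xN$ to $T_xN$, and let the $e_i$ span that subspace. Choosing them to be singular vectors of $L$ and using $g\ge\hat g$, we obtain
\begin{equation}\label{trnorm}
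\Big\|\sum_i\hat c(Le_i)c_i\Big\|\le\|L\|_1,
\end{equation}
where $\|L\|_1$ is the sum of the singular values of $L$ with respect to $\hat g$.

\subsection{An integral formula}

Let $D=\sum c_i\nabla_{e_i}$. For a vector field $V$, put
\[
\Dcal_V=D-\tfrac n2\hat c(V),\qquad \Pcal^V_X=\nabla_X+\tfrac12c(X)\hat c(V).
\]
Let $\Omega\subset N$ be a compact smooth domain, with outward unit normals $\nu$ for $g$ and $\hat\nu$ for $\hat g$. Along $\partial\Omega$ we have the symmetric involution $\tau=\hat c(\hat\nu)c(\nu)$. The next formula is essentially that of \cite[\S2]{WX25}; we prove it in our notation.

\begin{lemma}\label{intLemma}
If $\psi$ is a smooth section of $E$ over $\Omega$ with $\tau\psi=\psi$ on $\partial\Omega$, then
\[
\int_\Omega|\Dcal_V\psi|^2=\int_\Omega|\Pcal^V\psi|^2+\frac14\int_\Omega(\Qcal_V\psi,\psi)+\frac12\int_{\partial\Omega}(\Bcal_V\psi,\psi),
\]
where, with $e_n=\nu$ on $\partial\Omega$,
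\begin{align*}
\Qcal_V&=R_g+\sum_{i\ne j}c_ic_j[\hat c(Se_i),\hat c(e_j)]+2(n-1)\sum_i\hat c(\nabla^u_{e_i}V)c_i+n(n-1)|V|^2,\\
\Bcal_V&=H_g-(n-1)\<V,\hat\nu\>-\sum_{i<n}\hat c(\nabla^u_{e_i}\hat\nu)c_i.
\end{align*}
\end{lemma}

\begin{proof}
Expanding the squares gives
\[
|\Dcal_V\psi|^2-|\Pcal^V\psi|^2=|D\psi|^2-|\nabla\psi|^2-(n-1)(D\psi,\hat c(V)\psi)+\tfrac{n(n-1)}4|V|^2|\psi|^2.
\]
Since $\hat c(V)$ anticommutes with the $c_i$, Green's formula gives
\[
2\int_\Omega(D\psi,\hat c(V)\psi)=-\int_\Omega\sum_i(\hat c(\nabla^u_{e_i}V)c_i\psi,\psi)+\int_{\partial\Omega}(\hat c(V)c(\nu)\psi,\psi).
\]
If $Y\perp\hat\nu$, then $\hat c(Y)c(\nu)$ anticommutes with $\tau$. Hence the last integrand equals $\<V,\hat\nu\>|\psi|^2$.

Put $D^\partial=\sum_{i<n}c(\nu)c_i\nabla_{e_i}$. The Lichnerowicz formula \cite[II.8.17]{LM89} and \eqref{twist} give
\[
\int_\Omega\big(|D\psi|^2-|\nabla\psi|^2\big)=\frac14\int_\Omega\Big(R_g\psi+\sum_{i\ne j}c_ic_j[\hat c(Se_i),\hat c(e_j)]\psi,\psi\Big)-\int_{\partial\Omega}(D^\partial\psi,\psi).
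\]
For $i<n$, the operator $c(\nu)c_i$ anticommutes with $\tau$. Applying $D^\partial$ to $\tau\psi=\psi$, we get
\[
2(D^\partial\psi,\psi)=\sum_{i<n}\big(c(\nu)c_i(\nabla_{e_i}\tau)\psi,\psi\big)=\sum_{i<n}(\hat c(\nabla^u_{e_i}\hat\nu)c_i\psi,\psi)-H_g|\psi|^2.
\]
The lemma follows by combining these identities.
\end{proof}

Let $\hat\II$ be the second fundamental form of $\partial\Omega$ for $\hat g$. By \eqref{nablau}, $\nabla^u\hat\nu=\hat\II-\<Z,\hat\nu\>I$ on $T\partial\Omega$. So \eqref{trnorm} shows that
\begin{equation}\label{Best}
\Bcal_Z\ge H_g-\hat H\qquad\text{wherever }\ \hat\II\ge\<Z,\hat\nu\>I.
\end{equation}

\subsection{The curvature term}

By \eqref{curvu} we have $\Qcal_Z=R_g-\hat R+\Ecal$, where
\[
\Ecal=\Ecal(m,W)=\sum_{i\ne j}c_ic_j[\hat c(Se_i),\hat c(e_j)]+2(n-1)\sum_i\hat c(We_i-me_i)c_i+n(n-1)m
\]
is linear in the pair $(m,W)$.

At a given point, choose eigenvectors of $a$ as frames, so that $e_i=\lambda_i\hat e_i$ with $0<\lambda_i\le1$. Put $x_i=\lambda_i\hat c(\hat e_i)c_i$. These operators commute: on the basis element $\hat e_J=\bigwedge_{j\in J}\hat e_j$, the operator $x_i$ acts by $\lambda_i$ if $i\notin J$ and by $-\lambda_i$ if $i\in J$.

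For a symmetric endomorphism $L$, let $\ltr L$ be the sum of its $n-1$ smallest eigenvalues. This is the least trace of $L$ on a hyperplane, so $\ltr$ is superadditive.

\begin{lemma}\label{algLemma}\
\begin{enumerate}[\rm(1)]
\item If $W=wI$, then
\[
\Ecal=(m-w)\sum_{i\ne j}(1-x_i)(1-x_j)+w\sum_{i\ne j}(1-x_ix_j).
\]
\item If $\ltr W>0$ and $W<\frac m2I$ at a point, then $\Ecal\ge0$ there. Moreover, $\Ecal$ is positive definite unless $g=\hat g$ at that point.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that $W\hat e_i=W_i\hat e_i$ for all $i$. Then $c_ic_j[\hat c(Se_i),\hat c(e_j)]=-(2W_i-m)x_ix_j$, and so
\begin{equation}\label{Ediag}
\Ecal=\sum_{i\ne j}\big[m(1-x_i)(1-x_j)+2W_i\,x_i(1-x_j)\big].
\end{equation}
This gives (1).

For (2), we claim that $\Ecal\ge0$ whenever $\ltr W\ge0$ and $W\le\frac m2I$. Keep $c_i$ and $\hat e_i$ fixed, and regard $\Ecal$ as a function of $\lambda\in[-1,1]^n$. It is affine in each $\lambda_i$ separately, so it suffices to treat the case $\lambda_i=\pm1$. Replacing $c_i$ by $\lambda_ic_i$ preserves the Clifford relations, so we may take all $\lambda_i=1$. Now $\Ecal$ is unchanged when the same orthogonal matrix is applied to $(c_i)$ and to $(\hat e_i)$. We may therefore assume that $W$ is diagonal. Then \eqref{Ediag} holds, and the $x_i$ are commuting involutions.

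On a joint eigenspace where $x_i=-1$ exactly for $i\in J$, with $|J|=p$, we get
\[
\tfrac14\Ecal=p(p-1)m+p\sum_{i\notin J}W_i-(p-1)\sum_{i\in J}W_i.
\]
This vanishes if $p=0$. If $p\ge1$, pick $k\in J$. Then
\[
\sum_{i\notin J}W_i\ge-\sum_{i\in J\setminus\{k\}}W_i\ge-\frac{(p-1)m}2,\qquad \sum_{i\in J}W_i\le\frac{pm}2,
\]
which proves the claim.

Under the strict inequalities in (2), the claim applies to $(m-\epsilon,W-\epsilon I)$ for small $\epsilon>0$. By linearity and (1),
\[
\Ecal(m,W)\ge\Ecal(\epsilon,\epsilon I)\ge\epsilon\sum_{i\ne j}(1-\lambda_i\lambda_j).
\]
The right-hand side is positive unless all $\lambda_i=1$.
\end{proof}

\section{Rigidity of caps and half-balls}\label{secRig}

In this section we deduce Theorems~\ref{capThm}--\ref{openThm} from an existence statement, whose proof is deferred to Section~\ref{secExist}.

\begin{definition}
Let $B$ be either a closed geodesic ball in $\M$ or all of $\S^n$. Let $u\in C^\infty(B)$, and put $N=\{u>0\}$ and $\Gamma=N\cap\partial B$. The pair $(B,u)$ is \emph{admissible} if $du\ne0$ on $\{u=0\}$, the set $N$ is contractible, and $\hat\II\ge\<Z,\hat\nu\>I$ on $\Gamma$. A \emph{comparison metric} is a metric $g$ on $N$, smooth up to $\Gamma$, with
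\[
g\ge\hat g,\quad R_g\ge\hat R\ \text{ on }N,\qquad H_g\ge\hat H\ \text{ on }\Gamma.
\]
\end{definition}

\begin{prop}\label{existProp}
Let $(B,u)$ be admissible, and let $g$ be a comparison metric for which $\Ecal\ge0$ on $N$. Then $R_g=\hat R$, and $E$ has a nowhere vanishing section $\psi$ of even degree such that
\[
\Pcal^Z\psi=0,\quad\Ecal\psi=0\ \text{ on }N,\qquad\tau\psi=\psi\ \text{ on }\Gamma.
\]
\end{prop}

With Lemma~\ref{algLemma}(2), this gives the following.

\begin{cor}\label{strictCor}
If $(B,u)$ is admissible, and if $\ltr W>0$ and $W<\frac m2I$ on $N$, then $\hat g$ is the only comparison metric.
\end{cor}

\subsection{Parallel sections and Codazzi tensors}

Let $N$ and $g$ be as in Theorem~\ref{openThm}, with $g$ satisfying the inequalities there. Take $B=\S^n$ in the first case and $B=\B$ in the second. Let $u$ be $\sn$ of the signed distance to $\Pi$, positive on $N$. Then $\hat\nabla^2u=-\kappa u\hat g$, and so
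\[
W=0,\qquad m=u^{-2}.
\]
In the second case, $u$ is a multiple of $\sn(t)$ along each radius of $\B$, where $t$ is the distance to the center. Hence $\hat\II=\<Z,\hat\nu\>I$ on $\Gamma$. In both cases $(B,u)$ is admissible and $\Ecal\ge0$ by Lemma~\ref{algLemma}(1). Let $\psi$ be given by Proposition~\ref{existProp}.

\begin{lemma}\label{codLemma}
The tensor $b=(a-I)/u\ge0$ has rank at most one and satisfies $(\hat\nabla_Xb)Y=(\hat\nabla_Yb)X$. Along $\Gamma$, the normal $\hat\nu$ is an eigenvector of $b$.
\end{lemma}

\begin{proof}
The operator $\Ecal=u^{-2}\sum_{i\ne j}(1-x_i)(1-x_j)$ is diagonal in the basis $\hat e_J$. Its eigenvalue on $\hat e_J$ is positive if $|J|\ge2$. Since $\psi$ is even and $\Ecal\psi=0$, the section $\psi$ has degree zero. The equation $\Ecal\psi=0$ then says that at most one $\lambda_i$ differs from $1$. So $b$ has rank at most one.

By \eqref{connE}, the degree two part of $\Pcal^Z_X\psi=0$ reads
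\[
-\frac14\sum_{i,j}\<\Xi_X\hat e_i,\hat e_j\>\,\hat e_i\wedge\hat e_j+\frac12\,aX\wedge Z=0.
\]
That is, $\Xi_XY=\<aX,Y\>Z-\<Z,Y\>aX$. Together with \eqref{nablau}, this gives
\[
\nabla^a_XY=\hat\nabla_XY+du(Y)\,bX-\<bX,Y\>\hat\nabla u.
\]
Since $\nabla^g$ is torsion-free, $\nabla^a_X(aY)-\nabla^a_Y(aX)=a[X,Y]$. Substituting $a=I+ub$, we obtain
\[
(\hat\nabla_Xb)Y-(\hat\nabla_Yb)X=du(bX)\,bY-du(bY)\,bX.
\]
The right-hand side vanishes because $b$ has rank at most one.

On $\Gamma$, the condition $\tau\psi=\psi$ reads $\hat\nu\wedge a\nu+\<\hat\nu,a\nu\>=1$, so $a\nu=\hat\nu$. For $X$ tangent to $\Gamma$ we get $\<a\hat\nu,X\>=g(\nu,X)=0$. Hence $\hat\nu$ is an eigenvector of $a$, and thus of $b$.
\end{proof}

\subsection{Foliation and rigidity}

Let $O$ be the set of interior points of $N$ where $b\ne0$. For $x\in O$, let $\Pi_x\subset\M$ be the complete totally geodesic hypersurface tangent to $\ker b$ at $x$. The next argument is the classical one for developable hypersurfaces (cf.\ \cite{HN59}).

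\begin{lemma}\label{leafLemma}
At every point of $\Pi_x\cap N$, the kernel of $b$ is the tangent space of $\Pi_x$. Moreover, if we write $b=\mu\,\xi\otimes\xi$ locally on $O$ with $|\xi|=1$, then the $1$-form $\mu\xi$ is closed.
\end{lemma}

\begin{proof}
For $X\perp\xi$ and $Y=\xi$, the Codazzi equation gives
\[
\hat\nabla_X\xi=0,\qquad X\mu=\mu\<\hat\nabla_\xi\xi,X\>.
\]
Thus $\mu\xi$ is closed, and $\ker b$ integrates to a foliation of $O$ with totally geodesic leaves. Locally $\mu\xi=dh$, and the level sets of $h$ move with normal speed $\ell=1/\mu$. As they are all totally geodesic, $\hat\nabla^2\ell+\kappa\ell\hat g=0$ on each leaf. So $\ell''+\kappa\ell=0$ along geodesics in a leaf, and $\mu$ cannot tend to zero along such a geodesic in finite time.

Since $N$ is convex, any $y\in\Pi_x\cap N$ is joined to $x$ by a geodesic of $\Pi_x$ which lies in the interior of $N$, except perhaps at $y$. By the above, this geodesic stays in the leaf through $x$ until it reaches $y$, and $b(y)\ne0$. The assertion at $y$ follows by continuity.
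\end{proof}

\begin{proof}[Proof of Theorem~\ref{openThm}]
We may assume $O\ne\emptyset$. By Lemma~\ref{leafLemma}, two distinct hypersurfaces $\Pi_x$ and $\Pi_y$ cannot meet in $N$.

If $N$ is a hemisphere, then $\Pi_x\cap\Pi_y$ is a great $(n-2)$-sphere that misses $N$, so it lies in $\Pi$.

If $N$ is a half-ball, then $\Pi_x$ meets $\Gamma$. Indeed, $x$ lies in the convex hull of $\Pi_x\cap\partial\B$, while $\B\setminus N$ is convex. The intersection is transversal because $\B$ is strictly convex. Since $\hat\nu$ is an eigenvector of $b$, it is then tangent to $\Pi_x$. So every $\Pi_x$ contains the center of $\B$. Again $\Pi_x\cap\Pi_y$ has dimension $n-2$, and it lies in $\Pi$, since otherwise it would meet $N$.

In both cases, then, $A=\Pi_x\cap\Pi$ does not depend on $x$. Hence $O$ is a union of level sets of the angle $\theta$ around $A$, and $\xi=\pm\rho\,d\theta$ on $O$. As $\mu\xi$ is closed, $\mu\rho$ is a function of $\theta$. Since $u=\rho\sin\theta$, so is the eigenvalue $1+u\mu$ of $a$. This proves \eqref{lune}.

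Conversely, $\hat g=\bar g+\rho^2d\theta^2$, where $\bar g$ is the metric on a level set of $\theta$. Replacing $\theta$ by $\int\sqrt{1+\alpha}\,d\theta$ gives local isometries from \eqref{lune} to $\hat g$, and in the second case these preserve $\partial\B$. So $R_g=\hat R$ and $H_g=\hat H$.
\end{proof}

\begin{proof}[Proof of rigidity in Theorems~\ref{capThm} and~\ref{halfThm}]
Suppose that the metric \eqref{lune} extends continuously to a point of $A\cap\bar N$. If we approach this point with $\theta$ fixed, then $g-\hat g$ tends to $\alpha(\theta)\,\xi_\theta\otimes\xi_\theta$, where the unit vectors $\xi_\theta$, $0<\theta<\pi$, are pairwise non-parallel. The limit is independent of $\theta$, so $\alpha\equiv0$. This proves rigidity of $\B^+$ and of $\B_{\pi/2}$. For $T>\pi/2$, the cap $\B_T$ is a union of closed hemispheres.
\end{proof}

\subsection{Sharpness}

Let $T<\pi/2$, and let $t$ be the distance to the center of $\B_T$. The vector field $X=-\hat\nabla\cos t$ satisfies $\mathcal L_X\hat g=2\cos t\,\hat g>0$ on $\B_T$. So its flow $\varphi_\epsilon$ satisfies $\varphi_\epsilon^*\hat g>\hat g$ on $\B_T$ for small $\epsilon>0$. Multiplying $\varphi_\epsilon^*\hat g$ by a constant slightly less than $1$ completes the proof of Theorem~\ref{capThm}.

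For Theorem~\ref{halfThm}, use coordinates in which
\[
\hat g=\frac{4|dy|^2}{(1+\kappa|y|^2)^2},\qquad\B=\{|y|\le r\},\qquad u=\frac{2y_n}{1+\kappa|y|^2}.
\]
The vector field $X=y_ny-\frac12(r^2+|y|^2)\partial_n$ is tangent to $\partial\B$, and $\mathcal L_X\hat g=(1+\kappa r^2)u\,\hat g$ is positive on $K$. For small $\epsilon>0$ its flow therefore preserves $\B$ and satisfies $\varphi_\epsilon^*\hat g>\hat g$ on $K$. Let $g'$ be a metric on $\B$, close to $\hat g$, that is isometric to a geodesic ball with slightly larger sectional curvature and boundary mean curvature. Then $\varphi_\epsilon^*g'$ has the required properties.

\section{Existence of a parallel section}\label{secExist}

We now prove Proposition~\ref{existProp}. We work on compact subdomains of $N$. On the new part of their boundary $H_g$ is uncontrolled, and we compensate by enlarging the potential there.

\subsection{A choice of potential}

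\begin{lemma}\label{potLemma}
There exist a compact set $K\subset N$ with nonempty interior and, for a sequence $\epsilon\to0$, contractible compact smooth domains $N_\epsilon\supset K$ exhausting $N$ and vector fields $V_\epsilon$ on $N$, such that:
\begin{enumerate}[\rm(1)]
\item $V_\epsilon\to Z$ in $C^1$ on compact subsets of $N$;
\item $\Qcal_{V_\epsilon}>\Qcal_Z$ on $N\setminus K$;
\item $\Bcal_{V_\epsilon}\ge0$ on $\partial N_\epsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{The domains.} On $\Gamma$, the function $\<Z,\hat\nu\>$ is bounded above. Let $\omega$ be a large multiple of the squared distance to the center of $B$, or $\omega=0$ if $B=\S^n$. Put
\[
\phi=ue^{-\omega},\qquad Z'=\hat\nabla\log\phi=Z-\hat\nabla\omega.
\]
Then $\<Z',\hat\nu\><0$ on $\Gamma$. Where $\phi$ is small, we have $d\phi\ne0$, and $|Z|$ is comparable to $\phi^{-1}$.

Let $\epsilon$ be a small regular value of $\phi|_{\partial B}$. The field $Z'$ points strictly inward along both faces of $\{\phi\ge\epsilon\}$. Rounding off the corner, we obtain a smooth domain $N_\epsilon$ with
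\[
\{\phi\ge2\epsilon\}\subset N_\epsilon\subset\{\phi\ge\epsilon\},\qquad\<Z',\hat\nu\><0\ \text{ on }\partial N_\epsilon.
\]
The flow of $Z'$ deformation retracts both $N$ and $N_\epsilon$ onto $\{\phi\ge2\epsilon\}$. So $N_\epsilon$ is contractible.

\emph{A general estimate.} Consider $V=Z+U$ with $U=sZ'$, where $s>0$ is a function of $\phi$. Write $\dot s=\phi\,ds/d\phi$, and assume $\dot s\le s$. By \eqref{trnorm},
\[
\Qcal_V-\Qcal_Z\ge(n-1)\big[n(2\<Z,U\>+|U|^2)-2\|\nabla^uU\|_1\big].
\]
Where $\phi$ is small, \eqref{nablau} and \eqref{curvu} give $\nabla^uZ'=-|Z|^2(I+O(\phi))$. Hence, with $\pi_Z$ the orthogonal projection onto $Z$,
\begin{align*}
\nabla^uU&=-|Z|^2\big[sI-\dot s\,\pi_Z+O(\phi)(s+|\dot s|)\big],\\
2\<Z,U\>+|U|^2&=|Z|^2(2s+s^2)(1+O(\phi)).
\end{align*}
Since $\dot s\le s$, we have $\|sI-\dot s\pi_Z\|_1=ns-\dot s$. So there are constants $C,\phi_0>0$, independent of $s$, such that
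\begin{equation}\label{Qpert}
\Qcal_V-\Qcal_Z\ge(n-1)|Z|^2\big[ns^2+2\dot s-C\phi(s+s^2+|\dot s|)\big]
\end{equation}
at every point where $\phi\le\phi_0$ and $\dot s\le s$. Decrease $\phi_0$ so that $C\phi_0\le1$ and $K=\{\phi\ge\phi_0\}$ has nonempty interior.

\emph{The function $s$.} Fix a smooth function $\zeta$ on $\mathbf R$ that vanishes on $(-\infty,0]$, has $0\le\zeta'\le\frac14$, and tends to $\infty$ at $+\infty$. For $\Lambda>0$, put
\[
s=\frac{e^{C\phi}}{\Lambda^{-1}+\zeta(\log(\phi/2\epsilon))},\qquad V_\epsilon=Z+sZ'.
\]
Then $\dot s=C\phi s-\sigma$ with $0\le\sigma\le s^2/4$. As $\epsilon\to0$, both $s$ and $\dot s$ tend to zero on compact subsets of $N$, uniformly in $\Lambda$. This gives (1).

On $N\setminus K$ we have $\dot s\le s$, and the bracket in \eqref{Qpert} is at least
\[
(n-1)s^2-C\phi s+2\dot s-|\dot s|\ge(n-1)s^2-3\sigma\ge s^2/4.
\]
This gives (2).

Finally, $\Bcal_{V_\epsilon}=\Bcal_Z-(n-1)s\<Z',\hat\nu\>$. Where $\phi>2\epsilon$, the boundary of $N_\epsilon$ coincides with $\Gamma$, and $\Bcal_Z\ge0$ by \eqref{Best}. On the compact set $\partial N_\epsilon\cap\{\phi\le2\epsilon\}$ we have $s\ge\Lambda$. So (3) holds if $\Lambda=\Lambda(\epsilon)$ is large enough.
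\end{proof}

\subsection{Existence of a harmonic section}

\begin{lemma}\label{indexLemma}
There is a nonzero smooth even section $\psi_\epsilon$ over $N_\epsilon$ with $\Dcal_{V_\epsilon}\psi_\epsilon=0$ and $\tau\psi_\epsilon=\psi_\epsilon$ on $\partial N_\epsilon$.
\end{lemma}

\begin{proof}
Let $\eta$ be any $\hat g$-unit vector field along $\partial N_\epsilon$. The involution $\hat c(\eta)c(\nu)$ preserves parity. It anticommutes with $c(\nu)$, and with $c(\nu)c(X)$ for $X$ tangent to the boundary. Therefore $\hat c(\eta)c(\nu)\psi=\psi$ is a self-adjoint elliptic boundary condition for $\Dcal_{V_\epsilon}$ (see \cite[\S7]{BB12}). The part of the operator from even to odd sections is Fredholm, and its kernel consists of smooth sections. Its index is unchanged under zeroth order perturbations and under homotopies of $\eta$.

Since $a\nu$ is a positive multiple of $a^{-1}\hat\nu$, we have $\<a\nu,\hat\nu\>>0$. So $\eta=\hat\nu$ is homotopic to $\eta=a\nu$, for which the boundary condition reads $\iota_{a\nu}\psi=0$. Use $a$ to identify $E$ with the exterior bundle of $g$. Up to terms of order zero, we then have the operator $d+d^*$ with the absolute boundary condition. Its index is $\chi(N_\epsilon)=1$.
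\end{proof}

\subsection{Passing to the limit}

\begin{proof}[Proof of Proposition~\ref{existProp}]
We have $\Qcal_Z\ge0$. By Lemma~\ref{intLemma} and parts (2) and (3) of Lemma~\ref{potLemma}, $\psi_\epsilon$ cannot vanish identically on $K$. Normalize it so that $\int_K|\psi_\epsilon|^2=1$. The same lemmas give
\begin{equation}\label{small}
\int_{N_\epsilon}|\Pcal^{V_\epsilon}\psi_\epsilon|^2+\frac14\int_{N_\epsilon}(\Qcal_Z\psi_\epsilon,\psi_\epsilon)\le\frac14\sup_K\|\Qcal_{V_\epsilon}-\Qcal_Z\|\longrightarrow0.
\end{equation}

Let $\Omega\supset K$ be a connected compact smooth domain in $N$. Since $\Pcal^Z$ is a connection, a section in its kernel that vanishes at one point vanishes on $\Omega$. By Rellich's theorem it follows that
\[
\|\psi\|_{H^1(\Omega)}\le C_\Omega\big(\|\Pcal^Z\psi\|_{L^2(\Omega)}+\|\psi\|_{L^2(K)}\big)\qquad\text{for all }\psi.
\]
As $\Pcal^{V_\epsilon}-\Pcal^Z\to0$ uniformly on $\Omega$, the $\psi_\epsilon$ are bounded in $H^1(\Omega)$.

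A diagonal subsequence converges to an even section $\psi$, weakly in $H^1$ and strongly in $L^2$ on each such $\Omega$. In particular, $\int_K|\psi|^2=1$. By \eqref{small}, $\Pcal^Z\psi=0$ and $(\Qcal_Z\psi,\psi)=0$. The first equation shows that $\psi$ is smooth and nowhere zero. The second then gives $R_g=\hat R$ and $\Ecal\psi=0$. The condition $\tau\psi=\psi$ on $\Gamma$ passes to the limit by continuity of the trace map.
\end{proof}

\section{Generalizations}\label{secGen}

\subsection{Maps of nonzero degree}

\begin{theorem}\label{mapThm}
Let $(M,g)$ be a connected, possibly incomplete, spin $n$-manifold without boundary, with $R_g\ge n(n-1)$. Let $\pi/2\le T<\pi$, and let $f$ be a smooth proper $1$-Lipschitz map of nonzero degree from $M$ to the interior of $\B_T$. Then $R_g\equiv n(n-1)$. If $T>\pi/2$, then $f$ is an isometry.
\end{theorem}

\begin{proof}
Take $u=\cos t-\cos T$, where $t$ is the distance to the center. Then $W=wI$, with
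\[
w=-\frac{\cos T}u\ge0,\qquad m-w=\frac{1-\cos t\cos T}{u^2}>0.
\]
Let $E$ be the graded spinor bundle of $TM\oplus f^*T\S^n$, with the connection induced by $\nabla^g$ and $f^*\nabla^u$. It carries anticommuting Clifford actions $c$ and $\hat c$ as before. Lemmas~\ref{intLemma} and~\ref{algLemma}(1) hold with the same proofs, provided that $e_i$ is replaced by $df(e_i)$ inside $\hat c$, and the $\lambda_i\in[0,1]$ are the singular values of $df$. In particular, $\Ecal\ge0$.

In Lemma~\ref{potLemma} take $\omega=0$ and $N_\epsilon=f^{-1}(\{u\ge\epsilon\})$, where $\epsilon$ is a regular value of $u\circ f$. This set is compact because $f$ is proper, and (1)--(3) hold as before. Contractibility was needed only for Lemma~\ref{indexLemma}. In its place we use the following index formula (\cite[\S2]{WX25}; see also \cite{Lot21}): for a map $f$ from a compact spin manifold to a ball, taking boundary to boundary, the Dirac operator from even to odd sections of $E$, with the condition $\hat c(\hat\nu\circ f)c(\nu)\psi=\psi$, has index $\pm\deg f$. By self-adjointness we obtain a nonzero solution $\psi_\epsilon$, either even or odd.

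The limiting argument now gives $R_g\equiv n(n-1)$ and a nowhere vanishing $\psi$ with $\Ecal\psi=0$. If $T>\pi/2$, then $w>0$, so $\lambda_i\lambda_j=1$ for all $i\ne j$. Thus $f$ is a proper local isometry to a ball, and hence an isometry.
\end{proof}

\subsection{Unique continuation}

The next result says that the support of $g-\hat g$ obeys the maximum principle for minimal hypersurfaces, in the form studied by White \cite{Whi16}.

\begin{prop}\label{maxProp}
Let $g\ge\hat g$ be a metric with $R_g\ge\hat R$ on an open subset of $\M$, and let $\Scal$ be the support of $g-\hat g$. Let $F$ be smooth near $x_0\in\Scal$, with $\ltr\hat\nabla^2F(x_0)>0$. Then $F|_\Scal$ does not have a local maximum at $x_0$.
\end{prop}

\begin{proof}
Suppose that it does. Subtracting $F(x_0)+\dist(\cdot,x_0)^4$, we may assume that $F(x_0)=0$ and that the maximum is strict.

We first reduce to the case $dF(x_0)\ne0$. Let $B_0$ be a small closed ball around $x_0$, and for isometries $\varphi$ of $\M$ near the identity put $h(\varphi)=\max_{\Scal\cap B_0}F\circ\varphi$. For such $\varphi$ we have $\ltr\hat\nabla^2(F\circ\varphi)>0$ on $B_0$ and $F\circ\varphi<0$ on $\Scal\cap\partial B_0$. Since $F$ takes positive values arbitrarily near $x_0$, the continuous function $h$ attains all small positive values. By Sard's theorem, we can choose $\varphi$ so that $h(\varphi)$ is a positive regular value of $F$. Then $F\circ\varphi$ has a local maximum on $\Scal$ at a noncritical point. Replace $F$ and $x_0$ accordingly, and normalize as before.

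For small $r$, let $z$ be the point at distance $r/2$ from $x_0$ in the direction of $\hat\nabla F$. Let $B$ be the closed ball of radius $r$ around $z$. Then $F(z)\ge r/C$, where $C$ denotes constants independent of $r$. Choose $\delta\in(0,r)$ so small that $u=F+\delta$ is negative on $\Scal\cap\partial B$. Then $g=\hat g$ near $\Gamma$, so $g$ is a comparison metric on $N=\{u>0\}\subset B$.

Along each radius of $B$ we have $(u\sn'-u'\sn)'=-(u''+\kappa u)\sn=O(r)$. Hence
\[
u\sn'-u'\sn\ge u(z)-Cr^2>0.
\]
It follows that $N$ is star-shaped around $z$, and that $\hat\II>\<Z,\hat\nu\>I$ on $\Gamma$. So $(B,u)$ is admissible. Moreover, on $N$,
\[
0<u\le Cr,\qquad uW=\hat\nabla^2F(x_0)+O(r),\qquad u^2m=|dF(x_0)|^2+O(r).
\]
For small $r$, Corollary~\ref{strictCor} applies and gives $g=\hat g$ on $N$. But $N$ is a neighborhood of $x_0\in\Scal$, a contradiction.
\end{proof}

\subsection{Finitely many punctures}

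\begin{proof}[Proof of Theorem~\ref{punctThm}(1)]
Any $n$ points of $\S^n$ lie on an equator, so any $n+1$ points lie in a closed hemisphere. Now let $u_0$ be a height function with $\Sigma\subset\{u_0\le0\}$, and let $\Scal\subset\S^n\setminus\Sigma$ be the support of $g-\hat g$.

For $p\in\Sigma$ and $\delta\in[0,1]$, put
\[
y=1+\delta-\cos\dist(\cdot,p),\qquad G_{p,\delta}=\log y+\sqrt y.
\]
We have $\hat\nabla^2y\ge(1-y)\hat g$ and $|dy|^2\le2y$. So for $h$ increasing and concave, $\ltr\hat\nabla^2h(y)\ge(n-1)(1-y)h'+2yh''$. Since $n\ge3$ and $y\le3$, this gives
\begin{equation}\label{Gest}
\ltr\hat\nabla^2G_{p,\delta}\ge\frac{n-3}y+\frac{n-2}{2\sqrt y}-2(n-1)\ge\frac1{2\sqrt y}-2(n-1).
\end{equation}

\emph{Step 1: $\Scal\subset\{u_0<0\}$.} Let $x\notin\Sigma$ satisfy $u_0(x)\ge0$, and put $v=C+\sum_pG_{p,\delta}$. The function $\frac1{2\sqrt y}+(n-1)\log y$ is bounded below. So by \eqref{Gest} we can choose $C$, independent of $\delta$, such that
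\[
\ltr(\hat\nabla^2v+v\hat g)>0\ \text{ on }\S^n,\qquad v(x)>0.
\]
Then fix $\delta>0$ so small that $v<0$ on $\Sigma$.

Let $u=u_0+\epsilon v$. For small $\epsilon>0$ the pair $(\S^n,u)$ is admissible, and $N=\{u>0\}$ contains $x$ and misses $\Sigma$. On $N$ we have
\[
W=\frac\epsilon u(\hat\nabla^2v+v\hat g),\qquad m=\frac{u^2+|du|^2}{u^2}\ge\frac1{2u^2}.
\]
So Corollary~\ref{strictCor} applies for small $\epsilon$, and $g=\hat g$ near $x$.

\emph{Step 2: $\Scal=\emptyset$.} Let $G=\sum_pG_{p,0}$. By \eqref{Gest}, there is an open set $\Ucal\supset\Sigma$ with $\ltr\hat\nabla^2G>0$ on $\Ucal\setminus\Sigma$. By Step 1, $\hat\nabla^2u_0=-u_0\hat g$ is positive on $\Scal$, and uniformly so on the compact set $\Scal\setminus\Ucal$. Hence for small $\epsilon>0$ the function $F=u_0+\epsilon G$ has $\ltr\hat\nabla^2F>0$ at every point of $\Scal$. Also $F\to-\infty$ at $\Sigma$. If $\Scal$ were nonempty, $F|_\Scal$ would attain a maximum, contrary to Proposition~\ref{maxProp}.
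\end{proof}

The counterexample is obtained by placing a singularity modeled on the Schwarzschild metric of negative mass at each point of a fine net.

\begin{proof}[Proof of Theorem~\ref{punctThm}(2)]
Below, $\delta$ is small, and $C$ denotes positive constants that depend only on $n$. Choose a maximal subset $\{p_i\}\subset\Sigma$ with mutual distances at least $\delta$, and put $t_i=\dist(\cdot,p_i)$. At each point of $\S^n$ we have $t_i\le2\delta$ for at least one $i$, and $t_i\le3\delta$ for at most $C$ values of $i$.

Fix a smooth function $\gamma$ on $[0,\infty)$ with $\gamma'<0$ on $[0,3)$ and $\gamma=0$ on $[3,\infty)$. For a constant $\eta>0$, put
\[
G(s)=\int_s^\infty\gamma(\sigma)\sigma^{1-n}\,d\sigma,\qquad w=1-\eta\sum_iG(t_i/\delta).
\]
Since $G'\le0$ and $\cot t_i\le1/t_i$, with $s=t_i/\delta$ we have
\[
\Delta_{\hat g}\,G(t_i/\delta)\ge\delta^{-2}\Big(G''+\frac{n-1}sG'\Big)=-\delta^{-2}\gamma'(s)s^{1-n}.
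\]
Hence $-\Delta_{\hat g}w\ge\eta/(C\delta^2)$ away from the $p_i$. On $O=\{w>0\}$, where $w\le1$, the metric $g_1=w^{4/(n-2)}\hat g$ therefore satisfies
\begin{equation}\label{Rg1}
R_{g_1}=w^{-\frac{n+2}{n-2}}\Big(-\frac{4(n-1)}{n-2}\Delta_{\hat g}w+n(n-1)w\Big)\ge\frac\eta{C\delta^2}.
\end{equation}

On $\{t_i\le\delta/2\}$, the terms with $j\ne i$ contribute at most $C\eta/\delta$ to $|dw|$. As $G'(s)\to-\infty$ when $s\to0$, there is $r=r(n)<1/2$ such that $\partial w/\partial t_i>0$ on the punctured ball $\{0<t_i\le r\delta\}$. Now fix $\eta=\eta(n)$ so small that $w>1/2$ outside the open balls $\{t_i<r\delta\}$. Since $G(s)\to\infty$ when $s\to0$, we have $w\to-\infty$ at each $p_i$. We also have $t_i\ge\delta/C$ on $O$ for all $i$, and so $|dw|\le C/\delta$ on $O$.

Fix a smooth nondecreasing function $\zeta$ on $[0,1]$ with $\zeta(w)=w^3$ near $0$ and $\zeta=1$ on $[1/2,1]$. Define $f$ on $O$ to be the identity outside the balls $\{t_i<r\delta\}$, and inside them by
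\[
f(\exp_{p_i}y)=\exp_{p_i}(\zeta(w)\,y).
\]
Along each ray from $p_i$, the function $t_i\zeta(w)$ increases from $0$ with positive derivative. So $f$ is a diffeomorphism from $O$ onto $\S^n\setminus\{p_i\}$. With respect to $\hat g$,
\[
|df|\le C\big(\zeta(w)+\delta\,\zeta'(w)|dw|\big)\le Cw^2\le Cw^{2/(n-2)}.
\]
Thus $f^*\hat g\le C^2g_1$. The metric $g=2C^2(f^{-1})^*g_1$ satisfies $g>\hat g$, and by \eqref{Rg1} it satisfies $R_g>L$ once $\delta$ is small. It remains to restrict $g$ to $\S^n\setminus\Sigma$.
\end{proof}

\begin{thebibliography}{WWXZ26}

\bibitem[BB12]{BB12} C.~B\"ar and W.~Ballmann, \emph{Boundary value problems for elliptic differential operators of first order}, Surv. Differ. Geom. 17 (2012), 1--78.

\bibitem[BBHW24]{BBHW24} C.~B\"ar, S.~Brendle, B.~Hanke and Y.~Wang, \emph{Scalar curvature rigidity of warped product metrics}, SIGMA 20 (2024), Paper 035.

\bibitem[CZ24]{CZ24} S.~Cecchini and R.~Zeidler, \emph{Scalar and mean curvature comparison via the Dirac operator}, Geom. Topol. 28 (2024), 1167--1212.

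\bibitem[CLZ24]{CLZ24} J.~Chu, M.-C.~Lee and J.~Zhu, \emph{Llarull's theorem on punctured sphere with $L^\infty$ metric}, arXiv:2405.19724.

\bibitem[GS02]{GS02} S.~Goette and U.~Semmelmann, \emph{Scalar curvature estimates for compact symmetric spaces}, Differential Geom. Appl. 16 (2002), 65--78.

\bibitem[Gro18]{Gro18} M.~Gromov, \emph{Metric inequalities with scalar curvature}, Geom. Funct. Anal. 28 (2018), 645--726.

\bibitem[Gro19]{Gro19} M.~Gromov, \emph{Four lectures on scalar curvature}, arXiv:1908.10612.

\bibitem[HN59]{HN59} P.~Hartman and L.~Nirenberg, \emph{On spherical image maps whose Jacobians do not change sign}, Amer. J. Math. 81 (1959), 901--920.

\bibitem[HKKZ22]{HKKZ} S.~Hirsch, D.~Kazaras, M.~Khuri and Y.~Zhang, \emph{Rigid comparison geometry for Riemannian bands and open incomplete manifolds}, arXiv:2209.12857.

\bibitem[HLS22]{HLS} Y.~Hu, P.~Liu and Y.~Shi, \emph{Rigidity of 3D spherical caps via $\mu$-bubbles}, arXiv:2205.08428.

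\bibitem[JW26]{JW26} X.~Jiang and Z.~Wang, \emph{Hyperbolic comparison and rigidity for the hyperspherical radius}, arXiv:2610.28450.

\bibitem[LM89]{LM89} H.~B.~Lawson and M.-L.~Michelsohn, \emph{Spin Geometry}, Princeton University Press, 1989.

\bibitem[Lla98]{Lla98} M.~Llarull, \emph{Sharp estimates and the Dirac operator}, Math. Ann. 310 (1998), 55--71.

\bibitem[Lot21]{Lot21} J.~Lott, \emph{Index theory for scalar curvature on manifolds with boundary}, Proc. Amer. Math. Soc. 149 (2021), 4451--4459.

\bibitem[WWXZ26]{WWXZ26} G.~Wang, J.~Wang, Z.~Xie and B.~Zhu, \emph{Scalar-mean rigidity theorem and Llarull's theorem for nonspin manifolds}, arXiv:2609.15907.

\bibitem[WX23]{WX23} J.~Wang and Z.~Xie, \emph{Scalar curvature rigidity of degenerate warped product spaces}, arXiv:2306.05413.

\bibitem[WX24]{WX24} J.~Wang and Z.~Xie, \emph{Scalar curvature rigidity of spheres with subsets removed and $L^\infty$ metrics}, arXiv:2407.21312.

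\bibitem[WX25]{WX25} J.~Wang and Z.~Xie, \emph{Scalar-mean rigidity beyond warped product spaces}, arXiv:2512.05769.

\bibitem[Whi16]{Whi16} B.~White, \emph{Controlling area blow-up in minimal or bounded mean curvature varieties}, J. Differential Geom. 102 (2016), 501--535.

\bibitem[Xie21]{Xie21} Z.~Xie, \emph{A quantitative relative index theorem and Gromov's conjectures on positive scalar curvature}, with appendices by J.~Wang and Z.~Xie, arXiv:2103.14498.

\end{thebibliography}

\end{document}
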